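# Just infinite graded Lie algebras of finite width in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the just infinite positively graded Lie algebras of finite width over an algebraically closed field of characteristic zero. Each is metabelian, or commensurable with the positive part of a twisted loop algebra, or commensurable with the positive part of the Witt algebra. There is no restriction on the size of the width or on the degrees of the generators. This solves the just infinite case of the classification problem of Shalev and Zelmanov. As applications we prove Millionshchikov's conjecture on graded Lie algebras of maximal class, determine the just infinite naturally graded algebras of width two, and prove the Sierra–Walton conjecture for graded Lie algebras of finite width.

## 1. Introduction

Throughout, $F$ is an algebraically closed field of characteristic zero. A *graded* Lie algebra is a Lie algebra $L=\bigoplus_{n\ge1}L_n$ with $[L_i,L_j]\subset L_{i+j}$. It has *finite width* if the dimensions $\dim L_n$ are bounded. It is *just infinite* if it is infinite-dimensional and every nonzero graded ideal has finite codimension. The ideals $L_{\ge c}=\bigoplus_{n\ge c}L_n$ are its *tails*.

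The just infinite algebras are the simple objects of this theory. By Zorn's lemma, every finitely generated infinite-dimensional graded Lie algebra has a just infinite quotient, because its tails are finitely generated as ideals.

### Previous work

Shalev and Zelmanov [SZ2] posed the problem of classifying graded Lie algebras of finite width and called it "a formidable challenge". The earlier classifications known to me all concern width at most two.

* Fialowski [Fi] classified the algebras with $\dim L_n=1$ for all $n$ that are generated by $L_1$ and $L_2$. Shalev and Zelmanov [SZ1] treated algebras of finite coclass generated by $L_1$, and algebras of maximal class generated by $L_1$ and $L_2$.
* Millionshchikov [Mi1] classified the algebras generated by $L_1$ with $\dim L_n+\dim L_{n+1}\le3$. He described the full width two case as an immense task.
* Millionshchikov [Mi2] conjectured that there are exactly three algebras of maximal class of type $q$ (see Corollary 1.3). This was known for $q\le 3$, and under extra hypotheses for larger $q$ [BKT, T].

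For arbitrary width, Martínez and Zelmanov [MZ] proved that $L$ is locally nilpotent if all its homogeneous elements are ad-nilpotent. Mathieu's classification of simple $\mathbb Z$-graded algebras of polynomial growth [Ma1] does not apply here, since our algebras have no components of degree $\le0$.

### The result

Put $E_n=t^{n+1}\,d/dt$, so that $[E_k,E_l]=(l-k)E_{k+l}$. For $m\ge1$ and a finite-dimensional $\mathbb Z/m$-graded Lie algebra $\mathfrak g$, put
$$\mathcal W^{(m)}=\bigoplus_{j\ge1}FE_{jm},\qquad \mathcal L(\mathfrak g)=\bigoplus_{n\ge1}\mathfrak g_{n\bmod m}\,t^n .$$
The algebra $\mathcal W^{(m)}$ acts on $\mathcal L(\mathfrak g)$ by derivations. Let $\mathfrak a=Fh\oplus Fx$ with $[h,x]=x$.

**Theorem 1.1.** *A graded Lie algebra over $F$ is just infinite of finite width if and only if, for some $m\ge1$, it is isomorphic as a graded algebra to one of the following.*

* **(M)** *A graded subalgebra of $\mathcal L(\mathfrak a)$, where $\mathfrak a$ is $\mathbb Z/m$-graded with $h$ of degree $0$ and $x$ homogeneous. It contains a tail of $\mathcal L(Fx)$, and its image in $\mathcal L(Fh)$ is nonzero and finite-dimensional, with degrees of greatest common divisor $m$.*
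* **(L)** *A graded subalgebra of $\mathcal L(\mathfrak g)\rtimes\mathcal W^{(m)}$, where $\mathfrak g$ is a finite-dimensional simple Lie algebra with a $\mathbb Z/m$-grading. It contains a tail of $\mathcal L(\mathfrak g)$, and its image in $\mathcal W^{(m)}$ has dimension at most one.*
* **(W)** *A graded subalgebra of finite codimension in $\mathcal W^{(m)}$.*

The trichotomy is the expected one, and the contribution of this paper is its proof. It implies that such an algebra satisfies a polynomial identity and that $\dim L_n$ is eventually periodic. The analogous trichotomy fails in positive characteristic [CMN], and for Lie superalgebras in characteristic zero [MP].

Let $\mathfrak m_0=Fht\oplus xtF[t]$. Let $\mathfrak n_1,\mathfrak n_2$ be the positive parts of the affine algebras $A_1^{(1)},A_2^{(2)}$, with their Chevalley generators in degree one.

**Corollary 1.2.** *The just infinite graded Lie algebras generated by $L_1$ with all $\dim L_n\le2$ are $\mathfrak m_0,\mathfrak n_1,\mathfrak n_2$. Hence every infinite-dimensional naturally graded Lie algebra of width two maps onto one of these three.*

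**Corollary 1.3** (Millionshchikov's conjecture). *Let $q\ge2$ and $L=L_1\oplus\bigoplus_{n\ge q}L_n$, where these components are one-dimensional and $[L_1,L_n]=L_{n+1}$ for $n\ge q$. Then $L$ is isomorphic to the algebra generated by one of the pairs*
$$\{ht,\ xt^q\},\qquad \{ht,\ (h+x)t^q\},\qquad \{E_1,\ E_q\}.$$

**Corollary 1.4.** *The enveloping algebra of an infinite-dimensional graded Lie algebra of finite width is not Noetherian.*

Corollary 1.4 is a case of the Sierra–Walton conjecture [SW]. It complements the case of perfect graded algebras, proved by Mathieu [Ma2].

I do not classify the algebras that are not just infinite. Already in width one they occur in families with infinitely many parameters [Fi].

### Quoted theorems

Besides textbook material, the proof uses the following results. All hold over any algebraically closed field of characteristic zero.

**(Q1)** (Kostrikin–Zelmanov [KZ].) A Lie algebra generated by finitely many elements $x$ with $(\operatorname{ad}x)^2=0$ is nilpotent.

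**(Q2)** (Cartan's classification; see Guillemin [G].) Suppose an infinite-dimensional Lie algebra has a maximal subalgebra of finite codimension containing no nonzero ideal. Then it is isomorphic to a dense subalgebra of one of the algebras $W_r,S_r,CS_r,H_r,CH_r,K_r$ of formal vector fields in $r$ variables.

**(Q3)** ([Fi]; [SZ1, Theorem 7.1].) If $\dim L_n=1$ for all $n\geq1$, $[L_1,L_n]=L_{n+1}$ for $n\ge2$, and $[L_3,L_4]\ne0$, then $L\cong\mathcal W^{(1)}$ as a graded algebra.

**(Q4)** (Razmyslov [R].) Every matrix algebra has a multilinear polynomial whose values are scalar matrices, not all zero.

### Outline

A *commuting pair* is a pair of nonzero commuting homogeneous elements **of different degrees**. A subalgebra, not necessarily graded, is *transversal* if it has finite codimension and contains no tail. The model is the set of loops vanishing at $t=1$.

The main step, in §§3–4, shows that in a nonsolvable algebra a single commuting pair forces a transversal subalgebra to exist, after extending scalars. In §5, such a subalgebra leads either to a loop algebra or to a tail without commuting pairs. In §6, the latter case leads to the Witt algebra.

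The strategy of finding a subalgebra of finite codimension and then applying Cartan's theorem is borrowed from [Ma1]. The method of finding one is new.

## 2. Preliminaries

**In §§2–6, $L$ is nonsolvable and just infinite, and $\dim L_n\le d$ for all $n$.** A graded subspace has finite codimension exactly when it contains a tail.

**Lemma 2.1.**

1. *Every nonzero ideal of $L$, graded or not, has finite codimension.*
2. *Every nonzero graded ideal is nonsolvable, finitely generated, and has zero centralizer in $L$.*
3. *$L_K=L\otimes_F K$ is just infinite for every field $K\supset F$.*
4. *Every tail of $L$ is just infinite.*
5. *If $x\ne0$ is homogeneous, then $(\operatorname{ad}x)^2\ne0$.*

*Proof.* (1) The top components of the elements of a nonzero ideal $J$ span a graded ideal, which contains some $L_{\ge c}$. Hence $L=J+L_{<c}$.

(2) Let $I$ be such an ideal. Since $L/I$ is nilpotent, $I$ is nonsolvable. Thus $[I,I]$ has finite codimension, so $I$ is finitely generated. The centralizer of $I$ is a graded ideal. If it were nonzero, some tail would be abelian.

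(3) Let $L$ be generated in degrees $\le g$. An ideal containing $L_c,\dots,L_{c+g-1}$ then contains $L_{\ge c}$. Fix $n$. The vectors $v\in L_n$ whose ideal contains $L_c,\dots,L_{c+g-1}$ form a Zariski open set $U_c$, defined by rank conditions. These sets increase and cover $L_n\setminus\{0\}$, so one of them equals $L_n\setminus\{0\}$. By the Nullstellensatz this remains true over $K$.

(4) Let $I$ be a tail. Any graded ideal of $I$ of infinite codimension lies in a maximal such ideal $P$, so it suffices to show that $P=0$. The algebra $Q=I/P$ is just infinite. It is nonsolvable, since the derived terms of $I$ have finite codimension. If $I$ is generated in degrees $\le g$, then no $g$ consecutive components of $Q$ vanish, so $\dim Q_{\le N}\ge N/g-1$.

Suppose that $DP\not\subset P$, where $D=\operatorname{ad}y$ for a homogeneous $y\in L$. Then $J=(P+DP)/P$ is a nonzero graded ideal of $Q$. Write $P^j,J^j$ for the lower central series. The Leibniz rule gives $D^jP^{j+1}\subset P$ and
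$$D^j[p_1,\dots,p_j]\equiv j!\,[Dp_1,\dots,Dp_j]\pmod P\qquad(p_i\in P).$$
So $D^j$ induces a homogeneous surjection $P^j/P^{j+1}\to J^j$. Each $J^j$ contains a tail of $Q$. Hence each $P^j/P^{j+1}$ has dimension at least $N/g-O(1)$ in degrees $\le N$. Summing over $j\le dg+1$ contradicts $\dim L_{\le N}\le dN$. Thus $P$ is an ideal of $L$, and $P=0$.

(5) Suppose that $(\operatorname{ad}x)^2=0$, and let $I$ be the ideal generated by $x$. In the completion $\prod_n L_n$, consider the conjugates of $x$ under the group generated by all $\exp(\operatorname{ad}u)$, $u\in L$. Each has adjoint operator of square zero. Their span in $L/L_{>N}$ is stable under every $\exp(s\operatorname{ad}u)$. It is therefore an ideal, namely the image of $I$.

Choose $N$ with $L_{>N}\subset[I,I]$, and finitely many conjugates spanning $I/L_{>N}$. They generate $I/L_{>N'}$ for every $N'\ge N$. By (Q1), these quotients have bounded nilpotency class. So $I$ is nilpotent, contrary to (2). ∎

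## 3. Constructing transversal subalgebras

Let $K\supset F$ be algebraically closed. A $\mathbb Z$-graded space is *bounded* if the dimensions of its components are bounded.

Grade $R=K[\alpha,\beta]$ by $\deg\alpha=n$ and $\deg\beta=n'$, where $n\ne n'$ are positive integers. Fix $s,s'\in K^\times$, and for $f\in R$ put $f^*=f(s-\alpha,s'-\beta)$.

**Lemma 3.1.** *Let $U,V$ be bounded graded $R$-modules. Let $U'\subset U$ and $V'\subset V$ be submodules of finite codimension, not necessarily graded. Then every bilinear form $\omega:U'\times V'\to K$ satisfying*
$$\omega(fu,v)=\omega(u,f^*v)\qquad(f\in R)$$
*has finite rank.*

*Proof.* **Step 1. If $f,g$ are nonzero and homogeneous, then $f$ and $g^*$ are coprime.**

Let $z\in K^\times$ act on $K^2$ by $\rho_z=\operatorname{diag}(z^n,z^{n'})$, and put $p=(s,s')$. A common factor gives an irreducible curve $C$ such that $C$ is a component of $\{f=0\}$ and $p-C$ is a component of $\{g=0\}$. Both curves are $\rho$-invariant, since the acting group is connected. Thus $\rho_zp-C=p-C$, so $C$ is invariant under translation by each vector
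$$\rho_zp-p=\big((z^n-1)s,\ (z^{n'}-1)s'\big).$$
These vectors span $K^2$ because $n\ne n'$. The translations preserving $C$ form a Zariski closed subgroup, hence a subspace in characteristic zero. So $C=K^2$, which is absurd.

**Step 2. Some nonzero $f\in K[\alpha]$ satisfies $\omega(fU',V')=0$.**

First assume $U'=U$ and $V'=V$. Let $D$ bound the dimensions of their components. Let $T_U,T_V$ be the graded submodules of elements killed by a power of $\alpha$. Since $\alpha$ and $\alpha^*=s-\alpha$ generate the unit ideal, $\omega(T_U,T_V)=0$.

The modules $U/T_U$ and $V/T_V$ are torsion-free over $K[\alpha]$, of rank at most $nD$. So the action of $\beta$ on them is algebraic over $K(\alpha)$. Their annihilators in $R$ are therefore nonzero graded ideals. Choose a nonzero homogeneous $P$ killing both.

Let $u\in T_U$ be homogeneous. Since $\dim R_{Dnn'}>D$, some nonzero $P_u\in R_{Dnn'}$ kills $u$. The ideal
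$$\mathfrak i_u=\{f\in R:\omega(fu,V)=0\}$$
contains $P_u$ and a power of $\alpha$. It also contains $P^*$, because $\omega(P^*u,v)=\omega(u,Pv)$ and $Pv\in T_V$. By Step 1 and Bézout's theorem, $\dim R/\mathfrak i_u\le N$ for a number $N$ **independent of $u$**. Hence $\alpha^N\in\mathfrak i_u$.

This shows that $\omega(\alpha^NT_U,V)=0$, and symmetrically $\omega(U,\alpha^NT_V)=0$. The form $\omega_1(u,v)=\omega(\alpha^Nu,\alpha^Nv)$ thus descends to $U/T_U\times V/T_V$. It follows that $\omega_1(PU,V)=\omega_1(P^*U,V)=0$. By Step 1, the ideal $(P,P^*)$ contains a nonzero $f_1\in K[\alpha]$. Take $f=f_1\alpha^N(s-\alpha)^N$.

In general, choose a nonzero $g\in K[\alpha]$ with $gU\subset U'$ and $gV\subset V'$. Apply the case just proved to the form $\omega(gu,gv)$, and multiply the resulting polynomial by $gg^*$.

**Step 3. Finite rank.**

Let $\bar U,\bar V$ be the quotients of $U',V'$ by the kernels of $\omega$. By Step 2, $\alpha$ is algebraic on both. They are therefore finite sums of generalized eigenspaces, and $\omega$ pairs $\bar U_{(c)}$ nondegenerately with $\bar V_{(s-c)}$.

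If $c\ne0$, then $\alpha-c$ is bijective on $T_U$. Its cokernel on $U/T_U$ has dimension at most the rank of that module. So its cokernel on $U$ is finite-dimensional, and the same holds on $U'$. Hence $\bar U_{(c)}$ is finite-dimensional for $c\ne0$, and likewise so is $\bar V_{(c)}$. Since $c$ and $s-c$ are never both zero, all the generalized eigenspaces are finite-dimensional. ∎

**Proposition 3.2.** *Let $M$ be a bounded graded $L_K$-module such that, for each $c$, the subspace $L_{\ge c}M$ contains $M_i$ for all large $i$. Let $a,b\in L$ be homogeneous of different degrees. Suppose there are finite filtrations*
$$L_K=U^0\supset U^1\supset\dots\supset0,\qquad M=V^0\supset V^1\supset\dots\supset0$$
*by graded subspaces stable under $a$ and $b$, on whose factors the actions of $a$ and $b$ commute. If the operator $ab$ is not locally nilpotent on $V^0/V^1$, then $L_K$ has a transversal subalgebra.*

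*Proof.* Make each factor an $R$-module, with $\alpha,\beta$ acting as $a,b$. The localization $V=(V^0/V^1)[(\alpha\beta)^{-1}]$ is nonzero and bounded. So $V/(\alpha-1)V\cong V_0\oplus\dots\oplus V_{n-1}$ is nonzero and finite-dimensional, and $\beta$ acts invertibly on it. An eigenvector of $\beta$ in its dual pulls back to a nonzero functional $\lambda$ on $M$ with
$$\lambda(av)=\lambda(v),\qquad\lambda(bv)=s'\lambda(v),\qquad s'\ne0 .$$

Define $\omega(y,v)=\lambda(yv)$ on $L_K\times M$. Then
$$\omega([a,y],v)+\omega(y,av)=\omega(y,v),\qquad \omega([b,y],v)+\omega(y,bv)=s'\omega(y,v).$$

We show by descending induction on $i+j$ that $\omega$ has finite rank on $U^i\times V^j$. By induction, the subspaces
$$\{u\in U^i:\omega(u,V^{j+1})=0\},\qquad\{v\in V^j:\omega(U^{i+1},v)=0\}$$
have finite codimension in $U^i$ and $V^j$. They are stable under $a$ and $b$. The restriction of $\omega$ to them descends to their images in $U^i/U^{i+1}$ and $V^j/V^{j+1}$. It has finite rank there by Lemma 3.1 with $s=1$. This completes the induction.

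Thus $H=\{y\in L_K:\lambda(yM)=0\}$ has finite codimension, and it is plainly a subalgebra. Since $\lambda\circ a=\lambda$, the functional $\lambda$ is nonzero in arbitrarily large degrees. So $\lambda(L_{\ge c}M)\ne0$ for all $c$, and $H$ contains no tail. ∎

Say that $L$ has **property (T)** if $L_K$ has a transversal subalgebra for some algebraically closed $K\supset F$.

**Corollary 3.3.** *If $a,b$ is a commuting pair and $\operatorname{ad}a\operatorname{ad}b$ is not nilpotent, then $L$ has (T).*

*Proof.* Choose $v_j\in L_{n_j}$ with $(\operatorname{ad}a\operatorname{ad}b)^jv_j\ne0$. Fix a nonprincipal ultrafilter $\mathcal U$ on the indices $j$. Let $K$ be the corresponding ultrapower of $F$, and put
$$M=\bigoplus_{i\in\mathbb Z}M_i,\qquad M_i=\prod\nolimits_{\mathcal U}L_{n_j+i}.$$
This is a graded $L_K$-module with $\dim_KM_i\le d$. No power of $ab$ kills the element $(v_j)\in M_0$.

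Let $y_1,\dots,y_r$ be homogeneous generators of $L_{\ge c}$. Then $\sum_\nu[y_\nu,L]=[L_{\ge c},L]$ contains a tail. Hence $\sum_\nu y_\nu M$ contains $M_i$ for all large $i$. Apply Proposition 3.2 with the trivial filtrations. ∎

## 4. Every commuting pair gives property (T)

### Ad-nilpotent elements

**Proposition 4.1.** *If $L$ has a nonzero homogeneous ad-nilpotent element, then $L$ has (T).*

The proof uses the weight filtration of a nilpotent operator [D] and the Jordan algebra attached to an element with $(\operatorname{ad}x)^3=0$ [FGG].

*Proof.* **Step 1. The weight filtration.**

For a nilpotent operator $X$, put
$$\Lambda_i=\sum_{j\ge0}\ker X^{j+1}\cap\operatorname{im}X^{\max(i+j,0)} .$$
A decomposition into Jordan blocks makes $X$ the raising operator of an $\mathfrak{sl}_2$-action. Then $\Lambda_i$ is the sum of the weight spaces of weight $\ge i$. The second description shows that these filtrations are compatible with tensor products. The first shows that they are preserved by $X$-equivariant maps.

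So if $X=\operatorname{ad}x$ is nilpotent and $x\in L$ is homogeneous, the $\Lambda_i$ are graded subspaces with
$$[\Lambda_i,\Lambda_j]\subset\Lambda_{i+j},\qquad X\Lambda_i\subset\Lambda_{i+2}.$$
If $X^r\ne0=X^{r+1}$, then $L=\Lambda_{-r}$, $\Lambda_r\ne0$ and $\Lambda_{r+1}=0$. For $x\neq0$ we have $r\ge1$, so every $y\in\Lambda_r$ satisfies $(\operatorname{ad}y)^3L\subset\Lambda_{2r}=0$.

Call a nonzero homogeneous $x$ with $(\operatorname{ad}x)^3=0$ a *Jordan element*. We have just shown that one exists.

**Step 2. Choice of a Jordan element.**

For a Jordan element $x$, put $B_x=(\operatorname{ad}x)^2L=\Lambda_2$. Let $S(x)$ be the graded space of operators on $B_x$ spanned by
$$D(p,v):w\mapsto[[p,v],w],\qquad p\in B_x,\ v\in L .$$
Put $\mu(x)=\max_n\dim S(x)_n$. Then $\mu(x)\le d$. By Lemma 2.1(5), $B_x\ne0$, and each nonzero homogeneous $p\in B_x$ has $[[p,L],p]\ne0$. So $\mu(x)\ge1$. **Choose $x$ with $\mu(x)$ minimal.**

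Form the associated graded Lie algebra $G=\bigoplus_{i=-2}^2G_i$, where $G_i=\Lambda_i/\Lambda_{i+1}$. It retains the original grading, to which "homogeneous" and "degree" will refer. Adjoin to $G$ the derivation $e$ of weight $2$ induced by $\operatorname{ad}x$. Write $q_p=(\operatorname{ad}p)^2$. Then $q_e:G_{-2}\to G_2=B_x$ is bijective. The operator $D(p,v)$ depends only on the class of $v$ in $G_{-2}$.

The spaces $G_2\oplus Fe$ and $G_{-2}$ form a Jordan pair under $\{u,v,w\}=[[u,v],w]$. We need two standard consequences [Lo]. First, $G_{-2}$ is a Jordan algebra under $u\circ v=\{u,e,v\}$, and so is power-associative. Second, the fundamental formula
$$q_p\{u,q_pv,w\}=\{q_pu,v,q_pw\}\tag{4.1}$$
holds when $p$ is in one of the two spaces and $u,v,w$ are in the other.

**Step 3. No nonzero homogeneous $z\in G_{-2}$ satisfies $z\circ z=0$.**

Suppose that such a $z$ exists. Then $x'=q_ez\in G_2\subset L$ is a Jordan element. By (4.1), $q_{x'}=q_eq_zq_e$ on $G_{-2}$. Hence
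$$B_{x'}=q_{x'}G_{-2}=\varphi(G_2),\qquad\text{where }\varphi=q_eq_z:G_2\to G_2 .$$

Applying $\operatorname{ad}e$ to $[[z,e],z]=0$ gives $[x',z]=0$. So $\operatorname{ad}z$ commutes with $q_{x'}$ and kills $G_{-2}$, whence $[z,B_{x'}]=0$. For $p\in B_{x'}$, the operator $\operatorname{ad}p$ then commutes with $q_z$ and kills $G_2$. Therefore
$$[B_{x'},q_zG_2]=0.\tag{4.2}$$

Consider the following graded subspaces of $S(x)$:
$$S'=\operatorname{span}\{D(p,v):p\in B_{x'},\ v\in G_{-2}\},$$
$$S''=\operatorname{span}\{D(w,q_zq_ev):w\in G_2,\ v\in G_{-2}\}.$$
Restriction to $B_{x'}$ maps $S'$ onto $S(x')$, and it kills $S''$ by (4.2). Hence
$$\dim S(x)_n\ge\dim S(x')_n+\dim S''_n .$$
Two applications of (4.1) give
$$\varphi\, D(w,q_zq_ev)=D(\varphi w,v)\,\varphi .$$
So the operators in $S''$ preserve $\ker\varphi$, and their action on $G_2/\ker\varphi\cong B_{x'}$ gives a degree-preserving surjection $S''\to S(x')$. Thus $\mu(x)\ge2\mu(x')$, contradicting minimality.

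**Step 4. Two elements commuting in $G$.**

Take a nonzero homogeneous $f\in G_{-2}$. All its Jordan powers are nonzero, since a last nonzero power would have square zero. Put
$$h=[e,f],\qquad e_j=(\operatorname{ad}h)^je,\qquad f_j=(\operatorname{ad}h)^jf.$$
Up to sign, $f_j$ is the $(j+1)$-st Jordan power of $f$, so $f_j\ne0$.

From $[h,[e,f]]=0$ we get $[e_1,f]=-[e,f_1]$. Call this element $h'$. Since $[e,e_1]=[f,f_1]=0$, we have
$$[h',e]=e_2,\qquad[h',f]=-f_2,\qquad\text{and so}\qquad[h',h]=[e_2,f]-[e,f_2].$$
On the other hand,
$$2[h,h']=\big[h,\ [e_1,f]-[e,f_1]\big]=[e_2,f]-[e,f_2].$$
Hence $[h,h']=0$, and $(\operatorname{ad}h\operatorname{ad}h')^jf=(-1)^jf_{3j}\ne0$ for all $j$.

Lift $h,h'\in G_0$ to homogeneous elements $a,b\in\Lambda_0$. Then $\deg b=2\deg a$. Proposition 3.2 applies with $K=F$, $M=L$, and the weight filtration on both spaces. ∎

### The general case

**Theorem 4.2.** *If $L$ has a commuting pair, then $L$ has (T).*

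*Proof.* Suppose that (T) fails. By Corollary 3.3 and Proposition 4.1:

* (i) $\operatorname{ad}a\operatorname{ad}b$ is nilpotent for every commuting pair $a,b$;
* (ii) no nonzero homogeneous element is ad-nilpotent.

**Step 1. If $a\in L_n$ and $A=\operatorname{ad}a$, then $\ker A^2=\ker A$.**

Otherwise there is $y\in L_r$ such that $b=[a,y]$ is nonzero and commutes with $a$. Put $Y=\operatorname{ad}y$ and $B=\operatorname{ad}b$. Then $[A,Y]=B$ and $[A,B]=0$. The Leibniz rule gives the Kleinecke–Shirokov identity
$$A^jY^jv=j!\,B^jv\qquad(v\in\ker A).$$

Define the *height* of a nonzero vector $u$ killed by a power of $A$ to be the largest $i$ with $A^iu\ne0$. Put $J=d(n+r)$, and suppose that $B^Jv\ne0$ for some homogeneous $v\in\ker A$. Then $Y^jv$ has height $j$ for every $j\le J$. The vectors
$$A^{\ell r}\,Y^{J-\ell n}v,\qquad \ell=0,1,\dots,d,$$
all have degree $\deg v+Jr$. Their heights $J-\ell(n+r)$ are distinct, so they are linearly independent. This contradicts the bound $d$ on the width. Thus $B^J\ker A=0$.

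The map $A^i$ embeds $\ker A^{i+1}/\ker A^i$ in $\ker A$ and commutes with $B$. So $B$ is nilpotent on each $\ker A^N$. By (i), $B^NL\subset\ker A^N$ for some $N$. Hence $B$ is nilpotent, contradicting (ii).

**Step 2.** Let $a,b$ be a commuting pair. Put $A=\operatorname{ad}a$, $B=\operatorname{ad}b$ and $C=\ker A$. By (i) and Step 1, $B$ is nilpotent on $L/C$. Define
$$C^{(-1)}=L,\qquad C^{(0)}=C,\qquad C^{(i+1)}=\{u\in C^{(i)}:[u,L]\subset C^{(i)}\}\quad(i\ge0).$$
Each $C^{(i)}$ is stable under the subalgebra $C$, which contains $b$. The bracket gives $B$-equivariant embeddings
$$C^{(i)}/C^{(i+1)}\hookrightarrow\operatorname{Hom}\big(L/C,\ C^{(i-1)}/C^{(i)}\big).$$
By induction, $B$ is nilpotent on every $L/C^{(i)}$.

The ideal $I$ generated by $a$ is finitely generated as a Lie algebra. So for some $i$ it is generated by commutators $[y_1,[\dots[y_j,a]\dots]]$ with $j\le i$. The adjoint operator of such a commutator is a linear combination of products in which $A$ has at most $i$ factors $\operatorname{ad}y_\nu$ to its right. Every such product kills $C^{(i)}$.

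Thus $C^{(i)}$ centralizes $I$, so $C^{(i)}=0$. Then $B$ is nilpotent, contradicting (ii). ∎

## 5. Recognizing loop algebras

**Proposition 5.1.** *Some tail of $L$ either has no commuting pair or maps onto a finite-dimensional simple Lie algebra.*

*Proof.* By Theorem 4.2, we may assume that $L_K$ has a transversal subalgebra $H$. We first work over $K$, where Lemma 2.1 applies to $L_K$ and its tails.

The subspaces $H+(L_K)_{\ge c}$ decrease, and so they stabilize. Take $c$ in the stable range and put $I=(L_K)_{\ge c}$. Then $H\cap I$ is a proper subalgebra of $I$ whose sum with any tail of $I$ is $I$. Choose a maximal subalgebra $H'\supset H\cap I$ of $I$. Let $J$ be the largest ideal of $I$ contained in $H'$.

**Case 1: $J\ne0$.** Then $I/J$ is finite-dimensional. If it were solvable, $J$ would contain a derived term of $I$, hence a tail, forcing $H'=I$. So $I$ maps onto a simple algebra, which has the form $\mathfrak g\otimes K$ with $\mathfrak g$ simple over $F$.

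Since $L_{\ge c}$ is finitely generated, its homomorphisms into $\mathfrak g$ form an affine $F$-variety, in which the surjective ones form an open subset. This subset has a $K$-point, and hence an $F$-point.

**Case 2: $J=0$.** By (Q2), $I$ is dense in a Cartan algebra $\prod_{i\ge-2}X_i$ of vector fields in $r$ variables, taken with its standard grading.

Suppose that $r\ge2$. Each of these Cartan algebras contains the graded subalgebra $\mathfrak p=\bigoplus_{i\ge1}\mathfrak p_i$, where $\mathfrak p_i\subset X_i$ is the space of binary forms of degree $i+2$ under the Poisson bracket. We have $[\mathfrak p_1,\mathfrak p_i]=\mathfrak p_{i+1}$, because the left side is a nonzero submodule of an irreducible $\mathfrak{sl}_2$-module.

By density, choose four elements of $I$ whose lowest terms form a basis of $\mathfrak p_1$. Their commutators of length $\le N$ span a space of dimension at least $\sum_{i\le N}(i+3)$. But these commutators lie in degrees $O(N)$ of $L_K$, so they span a space of dimension $O(N)$. This is a contradiction.

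Hence $r=1$ and $I\subset K[[z]]\,d/dz$. Commuting elements of this algebra are linearly dependent, so $L_{\ge c}$ has no commuting pair. ∎

**Proposition 5.2.** *If a tail $I$ of $L$ has a surjective homomorphism $\pi$ onto a finite-dimensional simple algebra $\mathfrak g$, then $L$ is of type (L).*

*Proof.* **Step 1. A tail of $L$ is a tail of a loop algebra.**

The graded homomorphism $I\to\mathfrak g[t]$ sending $u\in I_n$ to $\pi(u)t^n$ is injective. Otherwise its kernel would contain a tail, and $\mathfrak g$ would be nilpotent. Identify $I$ with $\bigoplus V_nt^n$, where $V_n=\pi(I_n)$. For each $s\in F^\times$, evaluation at $s$ is a surjection $\pi_s:I\to\mathfrak g$.

The associative algebra generated by $\operatorname{ad}I$ is a graded subalgebra of $\operatorname{End}(\mathfrak g)[t]$. By Burnside's theorem, evaluation at $1$ maps it onto $\operatorname{End}\mathfrak g$. Substituting suitable homogeneous elements into the polynomial of (Q4) shows that it contains $t^j\cdot\mathrm{id}$ for some $j>0$. (Central polynomials are used for a related purpose in [Ma2].) Hence $V_n\subset V_{n+j}$, with equality for large $n$.

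The set $\Gamma=\{s:\ker\pi_s=\ker\pi\}$ is a subgroup of $F^\times$, being the stabilizer of $\ker\pi$ under the grading action. For $s\in\Gamma$ we have $\pi_s=\theta_s\pi$, where $\theta_s$ is an automorphism of $\mathfrak g$ acting on $V_n$ by $s^n$. Since $V_n\subset V_{n+j}$, this forces $s^j=1$. So $\Gamma$ is cyclic of some order $m$ dividing $j$. It defines a $\mathbb Z/m$-grading of $\mathfrak g$ with $V_n\subset\mathfrak g_{n\bmod m}$.

Let $s$ run over representatives of the $j$-th roots of unity modulo $\Gamma$. The kernels of these $\pi_s$ are distinct, so the combined map $I\to\mathfrak g^{j/m}$ is onto. The image of $I_n$ under it lies in that of $I_{n+j}$. For large $N$ we get
$$\sum_{n=N}^{N+j-1}\dim V_n\ \ge\ \frac jm\dim\mathfrak g .$$
Therefore $V_n=\mathfrak g_{n\bmod m}$ for all large $n$. Replacing $I$ by a smaller tail, we may assume that it is a tail of $\mathcal L(\mathfrak g)$.

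**Step 2. Derivations of $I$.**

Let $\delta$ be a derivation of $I$ of degree $r>0$, and let $\tau$ be multiplication by $t^m$. The Leibniz rule shows that $\gamma=[\delta,\tau]$ commutes with $\operatorname{ad}I$. Consequently
$$[u,\gamma\tau v]=\gamma[u,\tau v]=\gamma[\tau u,v]=[\tau u,\gamma v]=[u,\tau\gamma v].$$
As $I$ has zero centre, $\gamma$ commutes with $\tau$. It therefore extends $F[t^{\pm1}]$-linearly to
$$I\otimes_{F[t^m]}F[t^{\pm1}]=\mathfrak g[t^{\pm1}].$$
By Schur's lemma, $\gamma=\kappa t^{r+m}$ with $\kappa\in F$. Since $\gamma$ preserves $I$, we have $\kappa=0$ unless $m\mid r$.

The derivation $\delta-(\kappa/m)E_r$ commutes with $\tau$. So it extends to an $F[t^{\pm1}]$-linear derivation of $\mathfrak g[t^{\pm1}]$, which equals $\operatorname{ad}(ut^r)$ for some $u\in\mathfrak g$. It preserves $I$, so $u\in\mathfrak g_{r\bmod m}$.

Thus every element of $L$ acts on $I$ as an element of $\mathcal L(\mathfrak g)\rtimes\mathcal W^{(m)}$. Both algebras act faithfully on $I$, so we obtain a graded embedding of $L$ which is the identity on $I$. The image of $L$ in $\mathcal W^{(m)}$ is a finite-dimensional graded subalgebra. It has dimension at most one, because two distinct $E_k,E_l$ generate an infinite-dimensional algebra. ∎

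## 6. Recognizing the Witt algebra

We will obtain many copies of the Witt algebra from (Q3) and glue them with the following lemma. Its proof uses the quadratic elements $E_pE_q$ with $p+q$ fixed, in the spirit of [BF].

**Lemma 6.1.** *Let $\alpha,\beta$ be positive rationals with $\alpha+\beta<1$. Suppose that $\gamma:(\alpha+\mathbb Z_{\ge0})\times(\beta+\mathbb Z_{\ge0})\to F$ satisfies*
$$(k+l-s)\gamma(k,l)=(k-s)\gamma(k+s,l)+(l-s)\gamma(k,l+s)\tag{6.1}$$
*for all integers $s\ge1$. Then $\gamma(k,l)=\kappa\,(l-k)$ for a constant $\kappa$.*

*Proof.* The function $l-k$ is a solution. Let $p,q\ge1$, put $s=p+q$, and write
$$\pi_x=(x-q)(x+q-p)=x^2+(q-s)x+q(s-2q).$$
Apply (6.1) with $q$, and then apply it with $p$ to each term on the right. This gives
$$\begin{aligned}&(k-p)(l-q)\gamma(k+p,l+q)+(k-q)(l-p)\gamma(k+q,l+p)\\&\qquad=\pi_{k+l}\,\gamma(k,l)-\pi_k\,\gamma(k+s,l)-\pi_l\,\gamma(k,l+s).\end{aligned}\tag{6.2}$$
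For fixed $k,l,s$, the right side is a polynomial of degree $\le2$ in $p$.

**Step 1. $\gamma$ is affine along the interior of each long diagonal.**

Let $T$ be a large integer, $\Sigma=\alpha+\beta+T$, and $\phi(u)=\gamma(u,\Sigma-u)$. In (6.2) take $s=\Sigma-k-l$, and put
$$\sigma=k+l,\qquad\delta=k-l,\qquad u=k+p,\qquad u'=k+q=\Sigma+\delta-u .$$
Then $(k-p)(l-q)=\sigma(\sigma-\Sigma)+u'(\Sigma-u')$, and symmetrically for the other coefficient. So the left side of (6.2) equals $\sigma(\sigma-\Sigma)\Phi(u)+\Psi(u)$, where
$$\Phi(u)=\phi(u)+\phi(u'),\qquad\Psi(u)=u'(\Sigma-u')\phi(u)+u(\Sigma-u)\phi(u').$$

Fix $\varepsilon\in\{0,1\}$, and use the two points $(k,l)=(\alpha+\varepsilon,\beta)$ and $(\alpha+\varepsilon+1,\beta+1)$. They have the same $\delta=\alpha-\beta+\varepsilon$ and, for large $T$, different values of $\sigma(\sigma-\Sigma)$. Hence both $\Phi$ and $\Psi$ agree with polynomials of degree $\le2$ for $\varepsilon+2\le u-\alpha\le T-2$.

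Subtracting the functions $\Phi$ for $\varepsilon=1$ and $\varepsilon=0$ shows that $\phi(v+1)-\phi(v)$ is a polynomial of degree $\le2$ for $2\le v-\alpha\le T-3$. So $\phi$ agrees with a polynomial of degree $\le3$ for $2\le u-\alpha\le T-2$. Denote this polynomial also by $\phi$, and let $\phi_3$ be its cubic coefficient.

Put $c=(\Sigma+\delta)/2$, $u=c+w$ and $u'=c-w$. Then
$$u'(\Sigma-u')=c(\Sigma-c)+\delta w-w^2 ,$$
and the second summand of $\Psi$ is obtained from the first by $w\mapsto-w$. So the coefficient of $w^4$ in $\Psi$ is $2\delta\phi_3-\phi''(c)$, and it must vanish. Passing from $\varepsilon=0$ to $\varepsilon=1$ changes $2\delta\phi_3$ by $2\phi_3$ and changes $\phi''(c)$ by $3\phi_3$. Hence $\phi_3=0$, and then $\phi''=0$.

**Step 2. Comparing diagonals.**

By Step 1, for $k\ge\alpha+2$, $l\ge\beta+2$ and $\sigma=k+l$ large,
$$\gamma(k,l)=A_\sigma(l-k)+B_\sigma.$$
Substitute this in (6.1). Since $\sigma\notin\mathbb Z$, we obtain
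$$A_{\sigma+s}=A_\sigma,\qquad(\sigma-s)B_\sigma=(\sigma-2s)B_{\sigma+s}.$$
Using $s=1$ twice gives $\sigma B_\sigma=(\sigma-2)B_{\sigma+2}$. Using $s=2$ gives $(\sigma-2)B_\sigma=(\sigma-4)B_{\sigma+2}$. As $\sigma(\sigma-4)\ne(\sigma-2)^2$, we get $B_\sigma=0$. After subtracting a multiple of $l-k$, we may therefore assume that $\gamma$ vanishes on this region.

**Step 3. The remaining points.**

Fix any $(k,l)$ and take $s$ large. The left side of (6.2) vanishes for $2\le q\le s-2$, so the right side is the zero polynomial in $q$. The polynomials $1$, $q-s$, $q(s-2q)$ are linearly independent. Hence
$$P(k+l)\gamma(k,l)=P(k)\gamma(k+s,l)+P(l)\gamma(k,l+s)$$
for every polynomial $P$ of degree $\le2$. Taking $P(x)=(x-k)(x-l)$ gives $kl\,\gamma(k,l)=0$, so $\gamma(k,l)=0$. ∎

**Proposition 6.2.** *If a tail $I$ of $L$ has no commuting pair, then $L$ is of type (W).*

*Proof.* **Step 1. The large components are lines.**

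Suppose that $I_n,I_{n'}\ne0$ with $n<n'$. The kernel of the bracket $I_n\otimes I_{n'}\to I_{n+n'}$ contains no nonzero decomposable tensor. Comparing its codimension with the dimension of the Segre variety gives
$$\dim I_{n+n'}\ge\dim I_n+\dim I_{n'}-1 .$$
If $\dim I_n\ge2$, the dimensions of the spaces $I_{n'+jn}$ would be unbounded. So $\dim I_n\le1$ for all $n$.

The support of $I$ is closed under sums of distinct elements. Hence it contains all large multiples of its greatest common divisor $m$. Since $I$ has zero centralizer, all degrees occurring in $L$ are multiples of $m$. Divide the degrees by $m$. Then $\dim I_n=1$ for all $n\ge n_0$, for some $n_0$. Choose basis vectors $e_n\in I_n$ for these $n$.

**Step 2. Witt subalgebras.**

For $n\ge n_0$, the algebra $I^{(n)}=\bigoplus_{j\ge1}I_{jn}$, graded by $j$, satisfies the hypotheses of (Q3). So it has a *standard basis* $f_k\in I_k$, $k=n,2n,\dots$, with $[f_k,f_l]=(l-k)f_{k+l}$.

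Two standard bases differ by factors $\rho_j$ with $\rho_i\rho_j=\rho_{i+j}$ for $i\ne j$. The relations $\rho_2\rho_3=\rho_5=\rho_1^2\rho_3$ give $\rho_2=\rho_1^2$, and then $\rho_j=\rho_1^j$. Since $F$ is algebraically closed, it follows that for $n\mid N$ every standard basis of $I^{(N)}$ extends to one of $I^{(n)}$.

**Step 3. Gluing.**

Fix a large integer $M$, put $N=2\cdot M!$, and fix a standard basis $(f_s)$ of $I^{(N)}$. For each $n$ with $n_0\le n\le M$, extend it to $I^{(n)}$. Keep only the vectors $f_k$ with $k\in n+N\mathbb Z_{\ge0}$, and multiply them by a common scalar so that $f_n=e_n$. For all these $k$ and all positive multiples $s$ of $N$,
$$[f_s,f_k]=(k-s)f_{k+s}.$$

Let $n,n'\ge n_0$ with $n+n'\le M$. For $k\equiv n$ and $l\equiv n'$ modulo $N$, write $[f_k,f_l]=\gamma(k,l)f_{k+l}$. After dividing the indices by $N$, the Jacobi identity with $f_s$ is exactly (6.1). So
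$$[f_k,f_l]=\kappa_M(n,n')\,(l-k)f_{k+l},$$
where $\kappa_M$ is symmetric. It is nowhere zero, because there are no commuting pairs.

For $n+n'+n''\le M$, the Jacobi identity on the three residue classes reads
$$\kappa_1(l-k)(j-k-l)+\kappa_2(j-l)(k-l-j)+\kappa_3(k-j)(l-j-k)=0 .$$
Here $\kappa_1=\kappa_M(n,n')\kappa_M(n+n',n'')$, and $\kappa_2,\kappa_3$ are obtained by permuting $n,n',n''$ cyclically. This is a polynomial identity in $k,l,j$. The coefficients of $k^2$ and $l^2$ give $\kappa_1=\kappa_2=\kappa_3$. Thus
$$\kappa_M(n,n')\kappa_M(n+n',n'')=\kappa_M(n',n'')\kappa_M(n,n'+n'').\tag{6.3}$$

For $n\ne n'$, the value $\kappa_M(n,n')$ is determined by $[e_n,e_{n'}]$, so it is independent of $M$. Applying (6.3) to $(n,n,3n)$ shows that $\kappa_M(n,n)$ is also independent of $M$ once $M\ge5n$. Let $\kappa$ denote the limiting function.

The rule $e_n\cdot e_{n'}=\kappa(n,n')e_{n+n'}$ makes $F\oplus I_{\ge n_0}$ a commutative associative graded domain, and
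$$[e_n,e_{n'}]=(n'-n)\,e_n\cdot e_{n'}.$$
In its fraction field put $t=e_{n_0+1}/e_{n_0}$. Each $e_n/t^n$ is a ratio of two elements of the same one-dimensional component, and so is a scalar. Rescaling so that $e_n=t^n$ identifies $I_{\ge n_0}$ with $\bigoplus_{n\ge n_0}FE_n$.

**Step 4. The remaining components.**

Let $y\in L_r$, and write $[y,E_k]=g(k)E_{k+r}$ for $k\ge n_0$. Fix $k>\max(r,n_0)$, and put $g_j=g(jk)$ and $\rho=r/k\in(0,1)$. The Leibniz rule gives
$$(j-i)g_{i+j}=(j-i-\rho)g_i+(j-i+\rho)g_j .$$
One solution is $g_j=j-\rho$. Subtract a multiple of it to make $g_1=0$. Then $(j-1)g_{j+1}=(j-1+\rho)g_j$ for $j\ge2$. This recursion and the equation for $(i,j)=(2,3)$ give
$$\tfrac16(1+\rho)(2+\rho)(3+\rho)\,g_2=g_5=(2+\rho+\rho^2)\,g_2 .$$
That is, $(\rho^3+5\rho-6)g_2=0$. So $g_2=0$, and all $g_j$ vanish.

Hence the original function $g(l)/(l-r)$ is constant on the multiples of $k$. Taking common multiples shows that it is constant for all large $l$. So $y$ acts on a tail as a multiple of $E_r$. Elements of $L$ and of $\mathcal W^{(1)}$ are determined by their action on any tail. We therefore obtain a graded embedding $L\to\mathcal W^{(1)}$ whose image contains a tail. Restoring the original degrees gives type (W). ∎

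## 7. Proofs of the main results

### Proof of Theorem 1.1

The nonsolvable case follows from Propositions 5.1, 5.2 and 6.2.

**The solvable case.** This case is elementary, and we include it for completeness. The last nonzero derived term $A_0$ of $L$ is an abelian ideal of finite codimension. Let $A$ be its centralizer. The graded ideal $[A,A]$ is finite-dimensional, hence zero. So $A$ is abelian, and $N=L/A$ is a finite-dimensional nilpotent algebra acting faithfully on $A$. We have $N\ne0$, since a just infinite algebra is not abelian. Every nonzero graded submodule of $A$ has finite codimension.

Every nonzero homogeneous $N$-endomorphism of $A$ is injective, since otherwise its image would be a nonzero finite-dimensional submodule. Apply this to a nonzero homogeneous central element $z\in N$. It makes $A$ a torsion-free $F[z]$-module of finite rank. By Lie's theorem over the algebraic closure of $F(z)$, the algebra $[N,N]$ kills a nonzero vector of $A$. It therefore kills a submodule of finite codimension. Then $[N,N]A$ is a finite-dimensional submodule, hence zero. So $N$ is abelian.

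The unital associative algebra $R$ generated by $N$ in $\operatorname{End}A$ is now a commutative graded domain with bounded components. Its components have dimension at most one, since two independent elements of the same degree would have transcendental ratio. Inverting its nonzero homogeneous elements gives $F[t^{\pm m}]$, where $m$ is the greatest common divisor of the degrees in $N$. For a nonzero homogeneous $v\in A$, the submodule $Rv$ has finite codimension. So the corresponding localization $A'$ of $A$ is free of rank one.

Push out the extension along $A\subset A'$ to get $0\to A'\to L'\to N\to0$. If $\tilde z$ is a homogeneous lift of $z$, then $\operatorname{ad}\tilde z$ is bijective on $A'$ and induces zero on $N$. Its kernel is therefore a graded subalgebra complementary to $A'$. Thus $L\subset N\ltimes A'\subset\mathfrak a[t^{\pm1}]$, and $L$ has type (M).

**The converse.** All three types clearly have finite width. Let $J$ be a nonzero graded ideal.

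In type (W), $J$ contains some $E_k$, and hence a tail.

In type (M), $J$ contains some $xt^n$. By the condition on degrees, it contains $xt^{n+jm}$ for all large $j$.

In type (L), bracketing with the tail shows that $J$ contains some $ut^n\ne0$. Since $\mathfrak g$ is simple, it is spanned by iterated brackets of $u$ with one or more homogeneous elements. Each such element lifts to $L$ in every large degree of its residue class. So $J$ contains a tail of $\mathcal L(\mathfrak g)$.

In each case $J$ has finite codimension. ∎

### Proof of Corollary 1.2

The three algebras have width two [Mi1] and are just infinite by Theorem 1.1. Conversely, let $L$ be as in the statement. Then $\dim L_1=2$, which excludes type (W). In type (M) it forces $L_1=\mathfrak at$, so $L=\mathfrak m_0$.

In type (L), a nonzero image in $\mathcal W^{(m)}$ would lie in degree one. That would give $m=1$ and width at least $\dim\mathfrak g\ge3$. So $L\subset\mathcal L(\mathfrak g)$, all $\dim\mathfrak g_i\le2$, and $L_1=\mathfrak g_1t$.

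By Kac's theorem [K, Theorems 8.5 and 8.6], $\bigoplus_{n\in\mathbb Z}\mathfrak g_{n\bmod m}t^n$ is a derived affine algebra modulo its centre, graded by giving the Chevalley generators $e_0,\dots,e_\ell$ degrees $s_i\ge0$. Since $\mathfrak g_0$ contains no copy of $\mathfrak{sl}_2$, all $s_i$ are positive. So $L_1$ is spanned by the $e_i$ with $s_i=1$. A proper subset of the $e_i$ generates a finite-dimensional algebra. Hence all $s_i=1$ and $\ell=1$. The affine algebra is then $A_1^{(1)}$ or $A_2^{(2)}$, and $L$ is its positive part. ∎

### Proof of Corollary 1.3

Every nonzero graded ideal contains a tail, so $L$ is just infinite.

In type (L), width one forces $m\ge3$, so $L_1=Fut$ with $u\in\mathfrak g_1$. Then $L_1$ commutes with $ut^{1+jm}\in L$ for large $j$, contrary to the hypothesis.

In type (W), $L$ is generated by $E_1$ and $E_q$.

In type (M), the generator of $L_1$ has nonzero $h$-component, so $m=1$. After an automorphism of $\mathfrak a$, we may take this generator to be $ht$. The generator of $L_q$ has nonzero $x$-component. Rescaling it and $x$ turns it into $xt^q$ or $(h+x)t^q$. ∎

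### Proof of Corollary 1.4

Suppose that $U(L)$ is Noetherian. Then so is the enveloping algebra of every subalgebra of every quotient of $L$. In particular $L/[L,L]$ is finite-dimensional. So $L$ is finitely generated and has a just infinite quotient.

Algebras of types (M) and (L) contain infinite-dimensional abelian subalgebras, whose enveloping algebras are not Noetherian. An algebra of type (W) contains a subalgebra isomorphic to $\mathcal W^{(1)}$, whose enveloping algebra is not Noetherian by [SW]. Each case is a contradiction. ∎

## References

* [BF] Y. Billig, V. Futorny, *Classification of irreducible representations of Lie algebra of vector fields on a torus*, J. Reine Angew. Math. 720 (2016).
* [BKT] T. Barron, D. Kerner, M. Tvalavadze, *On varieties of Lie algebras of maximal class*, Canad. J. Math. 67 (2015); arXiv:1403.5793.
* [CMN] A. Caranti, S. Mattarei, M. F. Newman, *Graded Lie algebras of maximal class*, Trans. Amer. Math. Soc. 349 (1997).
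* [D] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980), §1.6.
* [FGG] A. Fernández López, E. García, M. Gómez Lozano, *The Jordan algebras of a Lie algebra*, J. Algebra 308 (2007).
* [Fi] A. Fialowski, *Classification of graded Lie algebras with two generators*, Moscow Univ. Math. Bull. 38 (1983).
* [G] V. Guillemin, *Infinite dimensional primitive Lie algebras*, J. Differential Geom. 4 (1970).
* [K] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.
* [KZ] A. Kostrikin, E. Zelmanov, *A theorem on sandwich algebras*, Trudy Mat. Inst. Steklov 183 (1990).
* [Lo] O. Loos, *Jordan Pairs*, Lecture Notes in Math. 460, Springer, 1975.
* [Ma1] O. Mathieu, *Classification of simple graded Lie algebras of finite growth*, Invent. Math. 108 (1992).
* [Ma2] O. Mathieu, *Weakly Noetherian Lie algebras and the Sierra–Walton conjecture*, arXiv:2605.18116.
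* [Mi1] D. Millionshchikov, *Narrow positively graded Lie algebras*, arXiv:1712.03718; and *Naturally graded Lie algebras (Carnot algebras) of slow growth*, arXiv:1705.07494.
* [Mi2] D. Millionshchikov, *The variety of Lie algebras of maximal class*, arXiv:0904.3181.
* [MP] O. A. de Morais Costa, V. Petrogradsky, *Fractal just infinite nil Lie superalgebra of finite width*, arXiv:1707.06614.
* [MZ] C. Martínez, E. Zelmanov, *Nil algebras and unipotent groups of finite width*, Adv. Math. 147 (1999).
* [R] Yu. Razmyslov, *On a problem of Kaplansky*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).
* [SW] S. Sierra, C. Walton, *The universal enveloping algebra of the Witt algebra is not noetherian*, Adv. Math. 262 (2014).
* [SZ1] A. Shalev, E. Zelmanov, *Narrow Lie algebras: a coclass theory and a characterization of the Witt algebra*, J. Algebra 189 (1997), 294–331.
* [SZ2] A. Shalev, E. Zelmanov, *Narrow algebras and groups*, J. Math. Sci. 93 (1999).
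* [T] M. Tvalavadze, *Lie algebras of maximal class with polynomial multiplication*, J. Lie Theory 26 (2016), 181–192.
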